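\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\D{{\mathbb D}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\cH{{\mathcal H}}
\def\cE{{\mathcal E}}
\def\cN{{\mathcal N}}
\def\cS{{\mathcal S}}
\def\cF{{\mathcal F}}
\def\f{\varphi}
\def\e{\varepsilon}
\def\la{\lambda}
\def\ac{{\rm ac}}
\def\Dom{\operatorname{Dom}}
\def\Ran{\operatorname{Ran}}
\newtheorem*{theo}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title[Spectral data of arbitrary Hankel operators]{Spectral data\\ of arbitrary Hankel operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the nonlinear Fourier transform of G\'erard and Grellier from compact Hankel operators to all Hankel operators with a square integrable symbol, whatever their spectral type and multiplicity. The data are a spectral shift function and a family of Schur functions, which are symmetric $2\times2$ matrices on the absolutely continuous spectrum. This answers a question of G\'erard, Pushnitski and Treil. The transform is injective and has an explicit inverse. Its range is characterized by a Plancherel identity, and this condition is local in the spectral variable. When the singular values accumulate only at $0$ and $\infty$, we obtain a bijection involving arbitrary inner functions. A single positive accumulation point can destroy surjectivity. As an application, the cubic Szeg\H{o} flow is linearized on the whole Hardy space.
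\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In their study of the cubic Szeg\H{o} equation \cite{GG1}, G\'erard and Grellier found that a compact Hankel operator can be recovered from the spectral analysis of two operators, itself and its shift. The purpose of this paper is to construct the corresponding transform with no assumption on the operator, and to determine its range.

Let $L^2_+$ be the Hardy space of the unit disc $\D$, with inner product $(f|g)$ linear in $f$. Let $\Pi$ be the Szeg\H{o} projector and $S$ the multiplication by $z$. For $u\in L^2_+$, set
$$H_uf=\Pi(u\overline f)\ ,\qquad K_u=S^*H_u=H_{S^*u}\ ,$$
on the domain of those $f\in L^2_+$ for which $\Pi(u\overline f)\in L^2_+$. These antilinear operators are bounded if $u\in BMO$ and compact if $u\in VMO$. By a theorem of G\'erard and Pushnitski \cite[Theorem 1.1]{GP3}, they are always \emph{selfadjoint}. This means that $(H_uf|g)=(H_ug|f)$ on the domain, and that the domain contains every $g$ for which $f\mapsto(H_uf|g)$ is bounded. Their squares are nonnegative selfadjoint linear operators, and
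$$K_u^2=H_u^2-(\,\cdot\,|u)u\ .$$
We write $|H_u|$ and $|K_u|$ for the square roots of $H_u^2$ and $K_u^2$.

\subsection{Inverse spectral theory beyond the compact case}
Denote by $u_s$ and $u'_s$ the orthogonal projections of $u$ onto $\ker(|H_u|-s)$ and $\ker(|K_u|-s)$. If $H_u$ is compact and nonzero, the positive values of $s$ with $u_s\ne0$ and those with $u'_s\neq0$ alternate in a sequence $s_1>s_2>\cdots$. The relations
\begin{equation}\label{GG}
su_s=\Psi\,H_uu_s\ ,\qquad K_uu'_s=s\Psi\,u'_s
\end{equation}
attach a finite Blaschke product $\Psi_r$ to each $s_r$. The main result of \cite{GG2}, see also \cite{GG4}, is the following.

\begin{theo}[G\'erard, Grellier]
The map $u\mapsto((s_r),(\Psi_r))$ is a bijection from the nonzero symbols of compact Hankel operators onto the pairs formed by a strictly decreasing positive sequence, finite or tending to $0$, and an arbitrary sequence of finite Blaschke products of the same length.
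\end{theo}

Several extensions to bounded operators are known. G\'erard and Pushnitski obtained a bijection when the Hankel matrices of $u$ and $S^*u$ are both nonnegative \cite{GP1}, and another one, involving arbitrary inner functions, when $|H_u|$ has finite spectrum \cite{GP2}. G\'erard, Pushnitski and Treil \cite{GPT} treated the case of simple spectrum. They proved that the spectral map is injective but not surjective, and described parts of its range. Liang and Treil \cite{LT} allowed any multiplicity. Their datum is a tuple of abstract operators, taken up to equivalence, and it comes from a Hankel operator exactly when a certain contraction is asymptotically stable. They made this datum concrete for compact operators. In the introduction of \cite{GPT}, finding a transparent form of the data when there is absolutely continuous spectrum with multiplicity is singled out as the fundamental open question.

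\subsection{Multiplicity and Schur functions}
Let $u\in L^2_+\setminus\{0\}$, and let $\rho,\rho'$ be the spectral measures of $|H_u|,|K_u|$ for the vector $u$. As in \cite{GP1}, we encode them by the spectral shift function $\xi$, defined by
\begin{equation}\label{D}
D(\zeta):=1-\int\frac{d\rho(s)}{s^2-\zeta}=\Big(1+\int\frac{d\rho'(s)}{s^2-\zeta}\Big)^{-1}=\exp\Big(-\int_0^\infty\frac{2s\,\xi(s)\,ds}{s^2-\zeta}\Big)\ .
\end{equation}
We use the following facts about rank one perturbations \cite{AD,Si}. Formula \eqref{D} is a one-to-one correspondence between measurable functions $\xi:(0,\infty)\to[0,1]$ with $\int s\xi\,ds<\infty$ and finite measures $\rho$ on $(0,\infty)$ with $\int s^{-2}d\rho\le1$. The mass of $\rho$ is $\int2s\xi\,ds$. The singular parts of $\rho$ and $\rho'$ are mutually singular. Their absolutely continuous parts are equivalent, with
$$d\rho_\ac=\delta^2\,d\rho'_\ac\ ,\qquad\delta(s):=|D(s^2+i0)|\ .$$
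In the compact case, $\xi$ is the indicator function of $\bigcup_j(s_{2j},s_{2j-1})$.

Let $\cS$ be the set of quadruples $\Lambda=(\xi,\Psi,\Psi',X)$ of the following kind. The function $\xi$ is as above and is not zero. The other entries are measurable families of holomorphic functions on $\D$ bounded by $1$. The function $\Psi_s$ is given for $\rho$-a.e.\ $s$, the function $\Psi'_s$ for $\rho'$-a.e.\ $s$, and $X_s$ for $\rho_\ac$-a.e.\ $s$. We normalize $\Psi'_0=1$ if $\rho'$ has an atom at $0$. The only constraint is that, for $\rho_\ac$-a.e.\ $s$, the matrix
$$\Theta_s(\la):=\begin{pmatrix}\Psi_s(\la^2)&\la X_s(\la^2)\\ \la X_s(\la^2)&\Psi'_s(\la^2)\end{pmatrix}$$
has norm at most $1$ for all $\la\in\D$. We put $X_s=0$ on a Lebesgue null set which carries the singular parts of $\rho$ and $\rho'$.

We now attach such a quadruple to $u$. Let $H,K$ be the restrictions of $H_u,K_u$ to $\cH=\overline{\Ran H_u}$. Write $H=J|H|$ and $K=J'|K|$, where $J,J'$ are conjugations (antiunitary involutions) of $\cH$ commuting with $|H|,|K|$ respectively. If $K$ has a kernel, it is spanned by $u'_0$, and we require $J'u'_0=u'_0$. Let $P$ be the orthogonal projector of $\cH$ onto the orthogonal complement of the cyclic subspace of $|H|$ generated by $u$. For every bounded Borel function $f$, we impose
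\begin{equation}\label{direct}
\begin{aligned}
\int f\,\Psi_s(z)\,d\rho&=\big((I-zPJ'PJ)^{-1}f(|H|)u\,\big|\,Ju\big)\ ,\\
\int f\,\Psi'_s(z)\,d\rho'&=\big((I-zJ'PJP)^{-1}f(|K|)J'u\,\big|\,u\big)\ ,\\
\int f\,X_s(z)\,\delta\,d\rho'_\ac&=\big((I-zJ'PJP)^{-1}J'PJf(|H|)u\,\big|\,u\big)\ .
\end{aligned}
\end{equation}

\begin{proposition}\label{data}
Formulae \eqref{D} and \eqref{direct} define an element $\Phi(u)$ of $\cS$. At a positive atom $s$ of $\rho$, respectively of $\rho'$, the function $\Psi_s$, respectively $\Psi'_s$, is the one given by \eqref{GG}.
\end{proposition}

Thus $\Phi$ extends the transform of \cite{GG2}.

\subsection{Main results}
Let $\Lambda\in\cS$, and set $\cE=L^2(\rho)\oplus L^2(\rho')$. The family $\Theta_s(\la)$ acts on $\cE$ as the contraction
\begin{equation}\label{Theta}
\Theta(\la)(f,g)=\big(\Psi(\la^2)f+\la\delta^{-1}X(\la^2)g\ ,\ \la\delta X(\la^2)f+\Psi'(\la^2)g\big)\ .
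\end{equation}
The function $\xi$ determines a unitary operator $V:L^2(\rho)\to L^2(\rho')$ and a contraction $G:L^2(\rho')\to L^2(\rho)$, by
\begin{equation}\label{VG}
V\frac1{s^2-\zeta}=\frac{D(\zeta)}{s^2-\zeta}\ ,\qquad sG=V^*s\ ,
\end{equation}
see Section \ref{triples}. With $\Omega(f,g):=(Gg,Vf)$, we set
\begin{equation}\label{inverse}
u_\Lambda(\la^2):=\Big(\Theta(\la)\big(I-\la\Omega\Theta(\la)\big)^{-1}(s^{-1},0)\,\Big|\,(1,0)\Big)_{\cE}\ ,\qquad\la\in\D\ .
\end{equation}

\begin{theorem}\label{main}
The map $\Phi:L^2_+\setminus\{0\}\to\cS$ is injective, and $u=u_{\Phi(u)}$. For every $\Lambda\in\cS$, formula \eqref{inverse} defines a function $u_\Lambda\in L^2_+$ such that
\begin{equation}\label{Plancherel}
\|u_\Lambda\|^2\le\int_0^\infty2s\,\xi(s)\,ds\ .
\end{equation}
The range of $\Phi$ is the set of $\Lambda$ for which equality holds.
\end{theorem}

Equality in \eqref{Plancherel} looks like a global constraint on $\Lambda$. In fact it can be checked near each positive value of $s$ separately, and nothing is required at $0$ or at $\infty$. In Section \ref{localization}, we associate to $\Lambda$ a relatively closed subset $Z(\Lambda)$ of $(0,\infty)$ with the following properties.

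\begin{theorem}\label{local}
A datum $\Lambda$ lies in the range of $\Phi$ if and only if $Z(\Lambda)$ is empty. If two data coincide on an open interval $I\subset(0,\infty)$, their sets $Z$ coincide on $I$. In particular, $\Lambda$ lies in the range if and only if, near every $s>0$, it coincides with the transform of some symbol.
\end{theorem}

The local condition is explicit in two situations. The first allows any $\xi$ and any multiplicity. The second is the analogue, for absolutely continuous spectrum, of the case of finite Blaschke products.

\begin{theorem}\label{explicit}
Let $\Lambda\in\cS$, and let $I\subset(0,\infty)$ be an open interval.
\begin{enumerate}
\item Assume that $\Psi'_s(z)=\omega(s)$ for $\rho'$-a.e.\ $s\in I$, where $\omega\in C^\infty(I)$ and $|\omega|=1$. Then $Z(\Lambda)\cap I$ is empty if and only if
$$\int_I\frac{1+z\,\omega(s)\Psi_s(z)}{1-z\,\omega(s)\Psi_s(z)}\,d\rho(s)$$
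has purely imaginary boundary values almost everywhere on the circle. The same holds with $(\Psi,\rho)$ and $(\Psi',\rho')$ exchanged.
\item Assume that, on $I$, $\xi$ is $C^\infty$ with values in $(0,1)$, and $\Theta_s$ is rational and inner, with $\det\Theta_s$ of constant degree and with Taylor coefficients $C^\infty$ in $s$. Then $Z(\Lambda)\cap I$ is empty if and only if the set of zeroes on the unit circle of
$$\Delta_s(z):=1-2\cos(\pi\xi(s))\,zX_s(z)+z^2X_s(z)^2-z\Psi_s(z)\Psi'_s(z)$$
does not depend on $s\in I$.
\end{enumerate}
\end{theorem}

For instance, take $\beta\in C_c^\infty(1,2)$ real valued, and
$$\xi=\tfrac12{\bf 1}_{(1,2)}\ ,\quad\Psi_s=-z\cos\beta(s)\ ,\quad\Psi'_s=\cos\beta(s)\ ,\quad X_s=\sin\beta(s)\ .$$
Part (1) applies off the support of $\beta$, and part (2) applies on $(1,2)$ with $\Delta_s=1+z^2$. Hence this datum comes from a symbol. Changing $\beta$ into $-\beta$ shows that $X$ cannot be omitted from the data.

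We next state the extension of the G\'erard--Grellier bijection. Call a \emph{list} a nonempty strictly decreasing sequence $(s_r)$ of positive numbers, indexed by an interval of $\Z$, with no accumulation point in $(0,\infty)$, and such that
$$\sum_j(s_{2j-1}^2-s_{2j}^2)<\infty\ .$$
The first index, if there is one, is required to be odd. If $s_{2j-1}$ is the last term, we put $s_{2j}=0$ in this sum. Lists which differ by an even shift of the indices are identified.

\begin{theorem}\label{discrete}
The map $\Phi$ induces a bijection from the set of $u\in L^2_+\setminus\{0\}$ such that the spectrum of $|H_u|$ has no accumulation point in $(0,\infty)$, onto the set of pairs $((s_r),(\Psi_r))$, where $(s_r)$ is a list and the $\Psi_r$ are arbitrary inner functions. The multiplicity of $s_r$, as an eigenvalue of $|H_u|$ for $r$ odd and of $|K_u|$ for $r$ even, is $1+\deg\Psi_r\le\infty$.
\end{theorem}

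Bounded lists with finite degrees give back the bijection of \cite{GG2}, and finite lists give back that of \cite{GP2}. It is natural to ask whether Theorem \ref{discrete} persists for pure point spectrum. It already fails for simple spectrum, real phases and one accumulation point.

\begin{theorem}\label{counter}
Let $0<p<1$ and $s_r^2=1+p^{r-1}$, $r\ge1$. Let $\xi$ be the indicator function of $\bigcup_{j\geq1}(s_{2j},s_{2j-1})$. Then $\rho$ is carried by the $s_{2j-1}$ and $\rho'$ by the $s_{2j}$. The datum with $\Psi=\Psi'=1$ lies in the range of $\Phi$. The datum with $\Psi_{s_{2j+1}}=\Psi'_{s_{2j+2}}=(-1)^j$, $j\ge0$, does not.
\end{theorem}

For irregular data, the criteria of Theorems \ref{main} and \ref{local} are exact, but we do not turn them into conditions as concrete as those of Theorem \ref{explicit}. Remark \ref{rotor} indicates the difficulty. We also do not know whether, for the transform of a symbol, the Schur functions must be inner almost everywhere on the continuous spectrum.

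\subsection{Applications to the cubic Szeg\H{o} equation}
The flow of $i\dot u=\Pi(|u|^2u)$ extends continuously to $L^2_+$ by \cite[Theorem 1.2]{GP3}.

\begin{theorem}\label{flow}
If $\Phi(u(0))=(\xi,\Psi,\Psi',X)$, then
$$\Phi(u(t))=\big(\xi\,,\ e^{-its^2}\Psi_s\,,\ e^{its^2}\Psi'_s\,,\ X_s\big)\ .$$
\end{theorem}

\begin{corollary}\label{ap}
If the spectrum of $|H_{u(0)}|$ has no accumulation point in $(0,\infty)$, the solution is almost periodic with values in $L^2_+$. On the other hand, there is a solution with $H_{u(0)}$ bounded and $|H_{u(0)}|$ pure point whose trajectory is not relatively compact in $L^2_+$.
\end{corollary}

Solutions in $BMO$ which are not almost periodic were first found in \cite{GPT}.

\subsection{Organization of the paper}
Section \ref{triples} introduces abstract pairs of antilinear operators and recognizes the Hankel pairs among them. The reduction to asymptotic stability used there is due to \cite{MPT,GPT,LT}. Section \ref{schur} classifies the abstract pairs by elements of $\cS$. Theorem \ref{main} is proved in Section \ref{inv}, and Theorem \ref{local} in Section \ref{localization}. The idea of studying stability through the absolutely continuous spectrum of a unitary operator built from the two phases comes from \cite{GPT}, where it is applied to simple spectrum. Proposition \ref{crit} and Theorem \ref{explicit}(1) extend that approach. Section \ref{regular} contains the proofs of Theorems \ref{explicit} and \ref{discrete}, Section \ref{limit} that of Theorem \ref{counter}, and Section \ref{szego} deals with the flow. The appendix proves the version of Pearson's theorem that we use.

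\section{Spectral decomposition of the pair $(H,K)$}\label{triples}

A \emph{triple} $(H,K,u)$ consists of two selfadjoint antilinear operators on a separable Hilbert space $\cH$ and of a vector $u\ne0$, such that
$$\ker H=\{0\}\ ,\qquad K^2=H^2-(\,\cdot\,|u)u\ .$$
It is \emph{minimal} if no proper closed subspace containing $u$ reduces both $H$ and $K$. Notice that $H$ and $K$ are selfadjoint in the usual sense on the real Hilbert space $(\cH,{\rm Re}(\cdot|\cdot))$. This provides their functional calculus and their polar decompositions. The objects $\rho,\rho',\xi,J,J',P$ are defined as in the introduction.

\subsection{The cyclic subspace}
The resolvent identity gives
\begin{equation}\label{res}
(H^2-\zeta)^{-1}u=D(\zeta)(K^2-\zeta)^{-1}u\ .
\end{equation}
Hence $u$ generates the same cyclic subspace $M$ under $|H|$ and under $|K|$. On $N:=M^\perp=\Ran P$, the operators $|H|$ and $|K|$ coincide. In particular $\ker K\subset M$. The maps
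$$\iota f=f(|H|)u\ ,\qquad\iota'g=g(|K|)u$$
are unitary from $L^2(\rho)$ and $L^2(\rho')$ onto $M$. By \eqref{res}, $V=\iota'^*\iota$ satisfies \eqref{VG}, so it commutes with complex conjugation. Since $\|sVf\|\le\|sf\|$, the map $sf\mapsto sVf$ extends to a contraction. Its adjoint $G$ satisfies $sGg=V^*sg$ whenever $sg\in L^2(\rho')$.

We shall need the formula
\begin{equation}\label{Cauchy}
Vf(\sigma)=\lim_{\zeta=\sigma^2+i\e,\ \e\downarrow0}\Big(\int\frac{f\,d\rho}{s^2-\zeta}+f(\sigma)D(\zeta)\Big)\qquad\rho'\text{-a.e.},
\end{equation}
for $f\in C_c^\infty(0,\infty)$. To prove it, observe that
$$Vf(\sigma)=f(\sigma)+\int\frac{f(s)-f(\sigma)}{s^2-\sigma^2}\,d\rho(s)$$
holds for $f=(s^2-\zeta)^{-1}$ by \eqref{VG}. It extends to $C_c^\infty$ by approximation in the $C^1$ norm of the variable $s^2$. Dominated convergence then gives \eqref{Cauchy} whenever $\sigma$ is not an atom of $\rho$.

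\subsection{Recognizing Hankel operators}
The operators $H,K$ have the same domain, and $\|Kx\|^2=\|Hx\|^2-|(x|u)|^2$. Hence there are a unique linear contraction $T$ and a unique vector $q$ such that
$$TH=K\ ,\qquad(Hx|q)=(u|x)\quad\text{for }x\in\Dom H\ .$$
We have $\|q\|\le1$ and $I-T^*T=(\,\cdot\,|q)q$. By selfadjointness, $Hq=u$, the operator $T^*$ preserves $\Dom H$, and $HT^*=K$. Therefore
\begin{equation}\label{HTq}
HT^{*n}q=T^nu\ ,\qquad(T^nHx|q)=(T^nu|x)\quad\text{for }x\in\Dom H\ .
\end{equation}
Define $\cF:\cH\to L^2_+$ by $\cF x=\sum_{n\ge0}(T^nx|q)z^n$. A telescoping sum gives
\begin{equation}\label{Fnorm}
\|\cF x\|^2=\|x\|^2-\lim_{n\to\infty}\|T^nx\|^2\ ,\qquad\cF T=S^*\cF\ .
\end{equation}

For a symbol $u\neq0$, we have $\ker H_u\subset\ker K_u$, so the restrictions to $\overline{\Ran H_u}$ form a triple, the \emph{Hankel triple} of $u$. In this case $T$ is the restriction of $S^*$, $q$ is the projection of $1$, and $\cF$ is the inclusion. This triple is minimal. Indeed, a reducing subspace orthogonal to $u$ is invariant under $T$ and orthogonal to $q$, so its elements have no nonzero Fourier coefficient.

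\begin{proposition}\label{hankel}
For a minimal triple, set $v=\cF u$. The following assertions are equivalent.
\begin{enumerate}
\item The triple is unitarily equivalent to the Hankel triple of a symbol.
\item $T^n\to0$ strongly.
\item $T^nu\to0$, that is, $\|v\|=\|u\|$.
\end{enumerate}
In this case, the symbol is $v$.
\end{proposition}

\begin{proof}
Only (3)$\Rightarrow$(1) requires a proof. By \eqref{Fnorm}, the space $\cH_0=\ker(I-\cF^*\cF)$ is the set of $x$ with $T^nx\to0$, so it contains every $T^nu$. For $x\in\Dom H$, \eqref{HTq} shows that the $n$-th Fourier coefficient of $\cF Hx$ is
$$(T^nu|x)=(\cF T^nu|\cF x)=(v|z^n\cF x)\ .$$
Thus $\cF x\in\Dom H_v$ and $\cF Hx=H_v\cF x$. Applying $S^*$ gives $\cF Kx=K_v\cF x$.

The four operators are selfadjoint, so $\cF^*$ intertwines them in the opposite direction. Hence $\cF^*\cF$ commutes with $H$ and $K$, and $\cH_0$ reduces both. By minimality, $\cF$ is an isometry. Its range reduces $H_v$ and $K_v$ and contains $v$. It lies in $\overline{\Ran H_v}$, because $H$ has dense range. It is equal to this space, because the Hankel triple of $v$ is minimal.
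\end{proof}

\section{Multiplicity and Schur functions}\label{schur}

\begin{proposition}\label{classif}
Formulae \eqref{D} and \eqref{direct} define a bijection from the unitary equivalence classes of minimal triples onto $\cS$.
\end{proposition}

We rely on the realization theorem for contractive functions \cite{Br,SF}. If $\Theta$ is holomorphic on $\D$ with values in the contractions of a Hilbert space $\cE$, there is a unitary operator $U$ on a space $\cE\oplus\cN$ such that
\begin{equation}\label{real}
\Theta(\la)=P_\cE U(I-\la P_\cN U)^{-1}|_\cE\ ,
\end{equation}
and such that the vectors $U^ne$, $n\in\Z$, $e\in\cE$, span a dense subspace. Such a realization is called minimal. Conversely, \eqref{real} is contractive for every unitary $U$. The formula says that $y'=\Theta(\la)y$ if and only if $U(y+\la\eta)=y'+\eta$ for some $\eta\in\cN$. If $\Theta$ is a rational inner matrix, then $\dim\cN=\deg\det\Theta$ for a minimal realization.

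Since $P_\cE(I-\la U)^{-1}|_\cE=(I-\la\Theta(\la))^{-1}$, the scalar products of the vectors $U^ne$ are determined by the Taylor coefficients $\Theta_n$. This yields the following \emph{lifting principle}. A unitary or antiunitary map which intertwines the Taylor coefficients of two such functions has a unique unitary or antiunitary extension which intertwines their minimal realizations. Set $\e=P_\cE-P_\cN$. Notice that $U^*$ has coefficients $\Theta_n^*$, and that $\e U$ has coefficients $(-1)^n\Theta_n$.

\subsection{From the triple to the data}
Let $\overline N$ be the conjugate Hilbert space of $N$, and set $\cN=N\oplus\overline N$. Let $C$ be the conjugation of $\cE\oplus\cN$ which is complex conjugation on $\cE$ and exchanges $N$ and $\overline N$. Through $\iota$ and $\iota'$, regard $J$ as acting on $L^2(\rho)\oplus N$ and $J'$ as acting on $L^2(\rho')\oplus N$. Define a unitary operator $U$ by
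\begin{equation}\label{U}
U=CJ\ \text{ on }L^2(\rho)\oplus N\ ,\qquad U=J'C\ \text{ on }L^2(\rho')\oplus\overline N\ .
\end{equation}
Let $\gamma$ be $1$ on the first of these spaces and $-1$ on the second. Let $L$ be the selfadjoint operator equal to $s$ on $\cE$ and to $|H|$ on $N$ and $\overline N$. Then
\begin{equation}\label{sym}
CUC=U^*,\quad\gamma U\gamma=\e U,\quad C\gamma C=\e\gamma,\quad L\text{ commutes with }U,C,\gamma,\e\ .
\end{equation}

Define $\Theta$ by \eqref{real}. By \eqref{sym}, $\Theta(\la)$ commutes with $s$, so it is a multiplication by a contractive matrix. Its off-diagonal blocks are carried by the part where $\rho$ and $\rho'$ are equivalent, which is the absolutely continuous part. The relations $C\Theta_nC=\Theta_n^*$ and $\gamma\Theta_n\gamma=(-1)^n\Theta_n$ show that this matrix is symmetric, with even diagonal entries and odd off-diagonal entries. Thus $\Theta$ has the form \eqref{Theta} for a unique element of $\cS$. Expanding \eqref{real} gives
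$$\Theta_{2n}(f,0)=\big(\overline{\iota^*J(PJ'PJ)^n\iota f},0\big)\ ,\quad\Theta_{2n+1}(f,0)=\big(0,\iota'^*(J'PJP)^nJ'PJ\iota f\big)\ ,$$
$$\Theta_{2n}(0,g)=\big(0,\iota'^*(J'PJP)^ng(|K|)J'u\big)\ ,$$
which is \eqref{direct}.

The realization $U$ is minimal. Indeed, the closed span of the $U^n\cE$ is invariant under $\e,C,\gamma,e^{itL}$, so it equals $\cE\oplus N_1\oplus CN_1$ for some $N_1\subset N$. Then $M\oplus N_1$ reduces $H$ and $K$, whence $N_1=N$.

\subsection{From the data to the triple}
Given $\Lambda\in\cS$, let $U$ be a minimal realization of \eqref{Theta}. By the lifting principle, complex conjugation, the map $(f,g)\mapsto(f,-g)$ and the group $e^{its}$ extend uniquely to operators $C,\gamma,R_t$ such that
$$CUC^{-1}=U^*\ ,\qquad\gamma U\gamma^{-1}=\e U\ ,\qquad R_tUR_t^{-1}=U\ .$$
They all commute with $\e$. The uniqueness of extensions gives in turn
$$C^2=\gamma^2=I,\quad\e C\gamma C=\gamma,\quad R_tR_{t'}=R_{t+t'},\quad\gamma R_t\gamma=R_t,\quad CR_tC=R_{-t}\ .$$
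For example, $\e C\gamma C$ agrees with $\gamma$ on $\cE$ and conjugates $U$ into $\e U$. The group $R_t$ is strongly continuous on the vectors $U^ne$, so $R_t=e^{itL}$, and \eqref{sym} holds. By minimality, the spectrum of $L$ is the support of $\rho+\rho'$. Since $\Psi'_0=1$, we also have $\ker L\subset L^2(\rho')$.

Set $N=\cN\cap\ker(\gamma-I)$, so that $\cN=N\oplus CN$. By \eqref{sym}, $J=CU$ is a conjugation of $L^2(\rho)\oplus N$, and $J'=UC$ is a conjugation of $L^2(\rho')\oplus N$. Both commute with $L$. On $\cH=L^2(\rho)\oplus N$, define
$$H=JL\ ,\qquad K=(V\oplus I)^*J'L\,(V\oplus I)\ ,\qquad u=1\in L^2(\rho)\ .$$
Since $V^*s^2V=s^2-(\,\cdot\,|1)1$, this is a triple, and its datum is $\Lambda$. It is minimal, because a reducing subspace $M\oplus N_1$ yields the subspace $\cE\oplus N_1\oplus CN_1$ reducing $U$.

Finally, if two minimal triples have the same datum, the identity of $\cE$ lifts to a unitary map intertwining their operators $U$. By uniqueness of extensions, it also intertwines $C,\gamma,L$, so it induces an equivalence of the triples. This proves Proposition \ref{classif}. \qed

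\medskip
We record a consequence of \eqref{U}, obtained by writing $\eta=\la\nu+Cn$. Let $z=\la^2\ne0$. The relation $(a,\la b')=\Theta(\la)(b,\la a')$ holds if and only if there are $n,\nu\in N$ such that
\begin{equation}\label{rel}
J(\iota b+z\nu)=\iota\overline a+n\ ,\qquad J'(\iota'\overline{a'}+n)=\iota'b'+\nu\ .
\end{equation}
If $b$ and $a'$ are carried by a Borel set $I$, then $n$ and $\nu$ belong to $N_I:={\bf 1}_I(L)N$.

\section{The inverse spectral theorem}\label{inv}

Let $(H,K,u)$ be the minimal triple with datum $\Lambda$. We claim that
\begin{equation}\label{claim}
\cF u=u_\Lambda\ .
\end{equation}
Fix $z=\la^2\in\D\setminus\{0\}$, and put $k=(I-\overline zT^*)^{-1}q$, so that $\cF x(z)=(x|k)$. By \eqref{HTq} and the closedness of $H$, we have $k\in\Dom H$ and $Hk=(I-zT)^{-1}u$. In other words,
\begin{equation}\label{k}
Hk-zKk=u\ .
\end{equation}
On $N$, the operators $|H|$ and $|K|$ are equal and injective. Hence \eqref{k} gives $PJk=zPJ'k$, and we may write
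$$k=\iota\overline a+n=\iota'\overline{a'}+n\ ,\qquad Jk=\iota b+z\nu\ ,\qquad J'k=\iota'b'+\nu\ ,$$
with $a'=Va$. These are the equations \eqref{rel}. Thus $y=(b,\la a')$ and $y'=(a,\la b')$ satisfy $y'=\Theta(\la)y$.

The component of \eqref{k} in $M$ reads $sb-zV^*sb'=1$, that is, $b=s^{-1}+zGb'$. Together with $a'=Va$, this gives
$$y=(s^{-1},0)+\la\Omega\Theta(\la)y\ .$$
Since $\cF u(z)=(u|k)=\int a\,d\rho=(y'|(1,0))$, we obtain \eqref{claim}.

Now $\|u\|^2=\int2s\xi\,ds$, so \eqref{Plancherel} follows from \eqref{Fnorm}. For a Hankel triple $\cF u=u$, whence $u=u_{\Phi(u)}$ and the injectivity of $\Phi$. The description of the range follows from Propositions \ref{hankel} and \ref{classif}. This proves Theorem \ref{main}.

It remains to check the second statement of Proposition \ref{data}. For a Hankel triple and an atom $s$ of $\rho$, we have
$$u_s(z)=(u_s|k)=\rho(\{s\})a(s)\ ,\qquad(Ju_s)(z)=(Jk|u_s)=\rho(\{s\})b(s)\ ,$$
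and $a(s)=\Psi_s(z)b(s)$. This is the first relation in \eqref{GG}. The second follows in the same way from $b'(s)=\Psi'_s(z)a'(s)$ at an atom of $\rho'$. \qed

\section{Localization in the spectral variable}\label{localization}

For the minimal triple with datum $\Lambda$, consider the unitary operator
$$W:=J'J\ .$$
Let $P_\ac(W)$ be the projector onto its absolutely continuous subspace. We define $Z(\Lambda)$ as the complement in $(0,\infty)$ of the largest open set $O$ such that
$$\f(|H|)\,W^nP_\ac(W)\to0\ \text{ strongly as }n\to+\infty\ ,\quad\text{for all }\f\in C_c^\infty(O)\ .$$
This largest set exists, by partitions of unity. We write $\equiv$ for equality modulo the trace class, and $\|\cdot\|_1$ for the trace norm. Cutoff functions $\f,\chi$ are real valued, with $\chi=1$ on the support of $\f$. The following consequence of Pearson's theorem is proved in the appendix.

\begin{lemma}\label{transfer}
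Let $W_1,W_2$ be unitary, and let $Y,F$ be bounded operators such that $W_2Y\equiv YW_1$ and $FY=Y$. If $FW_2^nP_\ac(W_2)\to0$ strongly, then $YW_1^nP_\ac(W_1)\to0$ strongly.
\end{lemma}

\subsection{Trace class estimates}
For $y>0$, set $r_y=(I+yH^2)^{-1}$ and $r'_y=(I+yK^2)^{-1}$.

\begin{lemma}\label{trace}
We have $\|[r_y,T]\|_1\to0$ as $y\to0$. For $\f\in C_c^\infty(0,\infty)$,
$$\f(|H|)\equiv\f(|K|)\ ,\qquad\f(|H|)W\equiv W\f(|H|)\equiv T\f(|H|)\equiv\f(|H|)T\ .$$
\end{lemma}

\begin{proof}
Put $w=r_yu$ and $c_y=y/D(-1/y)$, so that $c_y\sim y$ as $y\to0$. By \eqref{res}, $r'_y-r_y=c_y(\,\cdot\,|w)w$. For $x\in\Dom H$,
$$(r'_yT-Tr_y)Hx=K(r'_y-r_y)x=c_y(w|x)Kw=c_y(Hx|r_yq)Kw\ .$$
Since $\|Kw\|\le\|Hw\|\le\|u\|/(2\sqrt y)$, we get $\|[r_y,T]\|_1=O(\sqrt y)$.

By Duhamel's formula, an intertwining relation modulo the trace class between two bounded selfadjoint operators extends to smooth functions of them. Applied to $r_1$ and $r_1'$, this gives $\f(|H|)\equiv\f(|K|)$ and $[\f(|H|),T]\equiv0$. Next,
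$$W\f(|H|)=J'\f(|H|)J\equiv J'\f(|K|)J=\f(|K|)W\equiv\f(|H|)W\ .$$
Finally, let $\psi=(1+s^2)\f/s$. Then $\f(|H|)=Hr_1\psi(|H|)J$. Since $Kr_1$ and $Kr'_1$ are bounded and differ by rank one,
$$T\f(|H|)=Kr_1\psi(|H|)J\equiv Kr'_1\psi(|K|)J=J'\f(|K|)J\equiv W\f(|H|)\ .\qedhere$$
\end{proof}

\subsection{The local criterion}

\begin{proposition}\label{crit}
A datum $\Lambda$ lies in the range of $\Phi$ if and only if $Z(\Lambda)=\emptyset$.
\end{proposition}

\begin{proof}
Let $\hat T$ be the minimal unitary dilation of $T$ \cite{SF}, and $Q$ the projector onto $\cH$. The operator $I-T^*T$ has rank one. Since $\ker T^*=\ker K$ has dimension at most one, $I-TT^*$ has finite rank too. Hence $Q\hat T(I-Q)$ and $(I-Q)\hat TQ$ have finite rank. By Lemma \ref{trace}, $\f(|H|)Q$ intertwines $\hat T$ and $W$ modulo the trace class, in both directions.

Assume that $\Lambda$ lies in the range. Then $T^n\to0$ strongly, so $Q\hat T^n\to0$ strongly on the dilation space. Lemma \ref{transfer}, with $W_1=W$, $W_2=\hat T$, $Y=\f(|H|)$ and $F=Q$, gives $Z(\Lambda)=\emptyset$.

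Conversely, assume $Z(\Lambda)=\emptyset$. By Proposition \ref{hankel}, it suffices to prove that $T^nu\to0$. For $x\in\Dom H$, the sequence $(\hat T^nu|x)_{n\ge0}$ is square summable, by \eqref{HTq} and \eqref{Fnorm}. By the theorem of F.\ and M.\ Riesz, the spectral measure of $\hat T$ for the pair $(u,x)$ is absolutely continuous. Letting $x\to u$, we find that $u\in\Ran P_\ac(\hat T)$. Lemma \ref{transfer}, with $W_1=\hat T$, $W_2=W$, $Y=\f(|H|)Q$ and $F=\chi(|H|)$, now gives
$$\f(|H|)T^nu\to0\qquad\text{for every }\f\in C_c^\infty(0,\infty)\ .$$

It remains to exclude a loss at $0$ or at $\infty$. By \eqref{HTq}, we have $\|{\bf 1}_{[0,\e]}(|H|)T^nu\|\le\e$ for all $n$. At infinity, consider $B_y=(I-r_y)Q$. We have $0\le B_y\le I$, and $B_y\to0$ strongly as $y\to0$. By Lemma \ref{trace} and the finite rank of the off-diagonal blocks of $\hat T$, we also have $\|[B_y,\hat T]\|_1\to0$. Suppose that the spectral measure of a vector $x$ has a density bounded by $c$. Then $\sum_k|(\hat T^kx|e)|^2\le c\|e\|^2$ for every $e$, and a telescoping sum gives
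$$\sup_{n\geq0}\,(B_y\hat T^nx|\hat T^nx)\le(B_yx|x)+c\,\|[B_y,\hat T]\|_1\longrightarrow0\ .$$
Such vectors are dense in $\Ran P_\ac(\hat T)$, so the left hand side tends to $0$ for $x=u$ as well. Since ${\bf 1}_{[y^{-1/2},\infty)}(|H|)Q\le2B_y$, the tail of $T^nu$ at infinity is small uniformly in $n$. Hence $T^nu\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{local}}
Let $\Lambda_1,\Lambda_2$ coincide on $I$. Since $\xi_1=\xi_2$ there, the function $D_1/D_2$ extends holomorphically across the points $s^2$, $s\in I$, with positive values $g(s)$. By Stieltjes inversion,
$$\rho_1=g\rho_2\ ,\qquad\rho'_1=g^{-1}\rho'_2\ ,\qquad\delta_1=g\delta_2\qquad\text{on }I\ .$$
In particular it makes sense to say that the Schur functions coincide almost everywhere on $I$. Off the atoms of $\rho_2$, we have $\e D_2(\sigma^2+i\e)\to0$. Hence \eqref{Cauchy} gives
\begin{equation}\label{V12}
V_1f=V_2(gf)\quad\text{on }I\ ,\qquad f\in C_c^\infty(I)\ .
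\end{equation}

The map $(f,f')\mapsto(g^{1/2}f,g^{-1/2}f')$ is unitary from ${\bf 1}_I\cE_1$ onto ${\bf 1}_I\cE_2$, and intertwines the two functions \eqref{Theta}. The restrictions of $U_1,U_2$ to the ranges of ${\bf 1}_I(L_1),{\bf 1}_I(L_2)$ are minimal realizations of the restricted functions. The lifting principle therefore provides two unitary maps
$$j:{\bf 1}_I(|H_1|)\cH_1\to{\bf 1}_I(|H_2|)\cH_2\ ,\qquad j':{\bf 1}_I(|K_1|)\cH_1\to{\bf 1}_I(|K_2|)\cH_2\ .$$
The first intertwines the operators $J$ and $|H|$, and the second the operators $J'$ and $|K|$. They agree on the part of $N_1$ over $I$.

Let $\f,\chi\in C_c^\infty(I)$, and set $Y=j\f(|H_1|)$, $Y'=j'\f(|K_1|)$. These operators agree on $N_1$. By Lemma \ref{trace}, $V_1$ and $V_2$ commute with smooth cutoffs modulo the trace class. Using \eqref{V12}, we get
$$\iota_2'^*Y'\iota_1=g^{-1/2}\f V_1\equiv g^{-1/2}\f V_1\chi=g^{-1/2}\f V_2\,g\chi\equiv V_2\,g^{1/2}\f=\iota_2'^*Y\iota_1\ .$$
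Thus $Y\equiv Y'$, and
$$W_2Y=J'_2YJ_1\equiv J'_2Y'J_1=Y'W_1\equiv YW_1\ .$$
Since $\|Yx\|=\|\f(|H_1|)x\|$, Lemma \ref{transfer} with $F=\chi(|H_2|)$ shows that $Z(\Lambda_1)$ does not meet $I$ if $Z(\Lambda_2)$ does not. This applies to every subinterval, and symmetrically in $\Lambda_1,\Lambda_2$. With Proposition \ref{crit}, the proof is complete. \qed

\section{The range for regular data}\label{regular}

\subsection{One smooth phase. Proof of Theorem \ref{explicit}(1)}
Assume $\Psi'=\omega$ on $I$. Then $X=0$ on $I$. For $g$ carried by $I$, the vector $\Theta(0)(0,g)$ has the same norm as $g$, so $J'\iota'g=\iota'(\omega\overline g)$. Consequently $J'$ preserves $N_I$.

On $\cH_I:={\bf 1}_I(|H|)\cH=\iota({\bf 1}_IL^2(\rho))\oplus N_I$, define a conjugation $J''$ by
$$J''\iota f=\iota(\omega\overline f)\ ,\qquad J''=J'\ \text{ on }N_I\ .$$
The unitary operator $W_0=J''J$ on $\cH_I$ commutes with $|H|$. For $\f\in C_c^\infty(I)$, we have $(\omega\f)(|H|)\equiv(\omega\f)(|K|)$. Since $V$ commutes with complex conjugation, this gives $W\f(|H|)\equiv W_0\f(|H|)$. Apply Lemma \ref{transfer} in both directions with $Y=\f(|H|)$, and use $\|\f(|H|)W_0^nx\|=\|\f(|H|)x\|$. We find that
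$$Z(\Lambda)\cap I=\emptyset\iff P_\ac(W_0)=0\ .$$

The smallest subspace reducing $W_0$ and containing $\iota({\bf 1}_IL^2(\rho))$ is invariant under $J''$, $J$ and the functions of $|H|$. Its orthogonal complement in $\cH_I$ lies in $N$ and reduces $H$ and $K$, so it is zero. As $W_0$ commutes with $|H|$, it follows that $P_\ac(W_0)=0$ if and only if the spectral measure of $W_0$ for the vector $\iota{\bf 1}_I$ is singular.

To compute this measure, use \eqref{rel} with $a'=0$ and $b$ carried by $I$. Then $a=\Psi(z)b$, $b'=0$, and $W_0(\iota b+z\nu)=\iota(\omega a)+\nu$. Hence
$$(I-zW_0)(\iota b+z\nu)=\iota\big((1-z\omega\Psi(z))b\big)\ ,$$
and therefore
$$\big((I-zW_0)^{-1}\iota{\bf 1}_I\,\big|\,\iota{\bf 1}_I\big)=\int_I\frac{d\rho(s)}{1-z\omega(s)\Psi_s(z)}\ .$$
The criterion follows from Fatou's theorem.

If instead $\Psi=\omega$ on $I$, work on ${\bf 1}_I(|K|)\cH$. Put $J''\iota'g=\iota'(\overline{\omega g})$, $J''=J$ on $N_I$, and $W_0=J'J''$. Formula \eqref{rel} with $b=0$ gives
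$$(I-zW_0)\big(\iota'(\overline\omega a')+z\nu\big)=\iota'\big((1-z\omega\Psi'(z))\overline\omega a'\big)\ ,$$
and the rest of the argument is unchanged. \qed

\subsection{Discrete spectrum. Proof of Theorem \ref{discrete}}
If the spectrum of $|H_u|$ has no positive accumulation point, then $D$ is meromorphic away from $0$. Its positive poles and zeroes are simple and alternate, and $\xi(s)$ is $1$ or $0$ according as $D(s^2)$ is negative or positive. Thus $\xi$ is the indicator function of $\bigcup_j(s_{2j},s_{2j-1})$ for a unique list. Conversely, for such a function $\xi$, the measure $\rho$ is carried by the $s_{2j-1}$, and $\rho'$ by the $s_{2j}$ and possibly $0$, each $s_r$ being an atom. The spectrum of $L$ is the support of $\rho+\rho'$, so the spectrum of $|H|$ has no positive accumulation point.

The rest of the datum consists of one Schur function $\Psi_r$ for each $s_r$. Each $s>0$ has a neighborhood $I$ on which one of the measures $\rho,\rho'$ vanishes and the other has at most one atom. Theorem \ref{explicit}(1) applies there with $\omega=1$. Since $(1+z\Psi_r)/(1-z\Psi_r)$ has imaginary boundary values exactly when $\Psi_r$ is inner, we get
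$$Z(\Lambda)=\{s_r:\ \Psi_r\text{ is not inner}\}\ .$$
Theorems \ref{main} and \ref{local} give the bijection. Finally, $\cN\cap\ker(L-s_r)$ is the state space of a minimal realization of $\Psi_r(\la^2)$. Its dimension is $2\deg\Psi_r$, so $\dim(N\cap\ker(L-s_r))=\deg\Psi_r$. \qed

\subsection{Absolutely continuous spectrum. Proof of Theorem \ref{explicit}(2)}
Both conditions in the statement are local, so we may shrink $I$. We use the variable $t=s^2$. Let $2m$ be the degree of $\det\Theta_s$.

\subsubsection{A smooth model}
On $I$ we have $D(t+i0)=\delta e^{-i\pi\xi}$, with $\delta$ smooth and positive. Hence $d\rho=w^2dt$ and $d\rho'=w'^2dt$, where
$$\pi w^2=\delta\sin\pi\xi\ ,\qquad\pi w'^2=\delta^{-1}\sin\pi\xi\ .$$
Multiplication by $w$ and by $w'$ identifies ${\bf 1}_I\cE$ with $L^2(I,dt;\C^2)$, and $\Theta$ with the multiplication by $\Theta_s$.

Apply the construction of Section \ref{schur} to the single matrix function $\Theta_s$ on $\C^2$. It produces $U_s,C_s,\gamma_s$, and conjugations $J_s,J'_s$ of a space $\C\oplus N_s$ with $\dim N_s=m$. The vectors $U_s^ne_i$ span the realization space, and their scalar products are smooth in $s$. The operators $U_s,C_s,\gamma_s,\e$ send each of them to a finite combination of such vectors with smooth coefficients. Choose $m$ of them whose projections form a basis of $N_s$ on a small interval, and orthonormalize. This identifies $N_s$ with $\C^m$ in such a way that $J_s$ and $J'_s$ are smooth in $s$.

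The direct integral of the $U_s$ is a minimal realization of $\Theta$ on ${\bf 1}_I\cE$. Therefore ${\bf 1}_I(|H|)\cH$ and ${\bf 1}_I(|K|)\cH$ are two copies of $L^2(I;\C^{1+m})$, on which $J$ and $J'$ act pointwise by $J_s$ and $J'_s$.

\subsubsection{The operator $W$}
Let $\Pi_\pm$ be the projectors of $L^2(\R,dt)$ onto positive and negative frequencies. They commute with smooth compactly supported functions modulo the trace class, and complex conjugation exchanges them. For $\f,\chi\in C_c^\infty(I)$, formula \eqref{Cauchy} becomes
$$\chi V\f=\chi\big(2\pi i\,w'\Pi_+w+e^{-i\pi\xi}\big)\f\equiv\chi\big(e^{i\pi\xi}\Pi_++e^{-i\pi\xi}\Pi_-\big)\f\ .$$
Thus, with $v_\pm={\rm diag}(e^{\pm i\pi\xi},I_m)$, the passage from the first copy to the second is locally $v_+\Pi_++v_-\Pi_-$, modulo the trace class. Define the unitary matrices
$$W_\pm(s)=v_\mp J'_sv_\mp J_s\ ,$$
extended by the identity off $I$, and let $Y_\pm=\f\Pi_\pm:L^2(\R;\C^{1+m})\to\cH$, with values in the first copy. Composing $J$, the passage to the second copy, $J'$ and the passage back, we obtain
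\begin{equation}\label{Wpm}
WY_\pm\equiv Y_\pm W_\pm\ .
\end{equation}

Since $W_-=J_sW_+^{-1}J_s$, the two matrices have the same eigenvalues. To find them, let $z=\la^2$ have modulus one. The equation $zW_+x=x$ for $x=(b,z\nu)$ is the system \eqref{rel} for $J_s,J'_s$, together with $a'=e^{i\pi\xi}a$ and $b=ze^{-i\pi\xi}b'$. By minimality, the compression of $U_s$ to its state space has no unimodular eigenvalue. So $y=(b,\la a')$ determines $n$ and $\nu$, and the system reduces to
$$y=\la\begin{pmatrix}0&e^{-i\pi\xi}\\ e^{i\pi\xi}&0\end{pmatrix}\Theta_s(\la)\,y\ .$$
The determinant of this system is $\Delta_s(z)$. Hence the eigenvalues of $W_\pm(s)$ are the inverses of the unimodular zeroes of $\Delta_s$.

\subsubsection{Conclusion}
Assume that these zeroes do not depend on $s$. Then a fixed nonzero polynomial $R$ annihilates $W_\pm(s)$ for $s\in I$. By \eqref{Wpm}, $R(W)\f(|H|)$ is compact, and so is $\f(|H|)R(W)$. Thus $\f(|H|)W^nR(W)x\to0$ for every $x\in\Ran P_\ac(W)$. The vectors $R(W)x$ are dense in that space, so $Z(\Lambda)\cap I=\emptyset$.

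Assume now that the zeroes depend on $s$. On a dense open subset of $I$, the eigenvalues and eigenprojectors of $W_\pm$ are smooth. The characteristic polynomial is not constant. Hence, on some subinterval, there is an eigenvalue $e^{i\theta(t)}$ with $\theta'\ne0$. Let $\pm$ be the sign of $\theta'$. Choose a smooth function $x\neq0$, compactly supported in this subinterval, with $W_\pm x=e^{i\theta}x$, and take $\f=1$ on its support. Then $x\in\Ran P_\ac(W_\pm)$, and integration by parts gives $\Pi_\mp(e^{in\theta}x)\to0$. Therefore $\|Y_\pm W_\pm^nx\|\to\|x\|\neq0$. By \eqref{Wpm} and Lemma \ref{transfer}, $Z(\Lambda)$ meets $I$. \qed

\section{Singular values with a positive limit}\label{limit}

In this section we prove Theorem \ref{counter}. The mechanism is a discrete relative of Krein's example of two spectral projections with a noncompact difference \cite{Kr}. Here
$$D(\zeta)=\prod_{j\ge0}\frac{1+p^{2j+1}-\zeta}{1+p^{2j}-\zeta}\ .$$
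For $\e>0$, the function $\mu(x)=(px+\e)/(x+\e)$ is decreasing and at most $1$ on $x>0$. Since $D(1-\e)=\prod_j\mu(p^{2j})$, we get
$$1\ge D(1-\e)^2\ge\prod_{i\ge-1}\mu(p^i)=\frac\e{p^{-1}+\e}\ .$$
So neither $\rho$ nor $\rho'$ has an atom at $s=1$. They are therefore carried by the points $s_{2j+1}$ and $s_{2k+2}$, $j,k\geq0$, with masses $\tau_j^2$ and $\kappa_k^2$. The datum $\Psi=\Psi'=1$ lies in the range by Theorems \ref{local} and \ref{explicit}(1). This also follows from \cite{GP1}.

Computing the residues of $D$ and $1/D$, we find
$$\tau_j^2=c_1p^{3j}\prod_{l=1}^j\frac{1-p^{2l-1}}{1-p^{2l}}\ ,\qquad\kappa_k^2=c_2p^k\prod_{l=1}^k\frac{1-p^{2l+1}}{1-p^{2l}}\ ,$$
with $c_1,c_2>0$. By \eqref{Cauchy}, the matrix of $V$ in the natural orthonormal bases is
$$V_{kj}=\frac{\kappa_k\tau_j}{p^{2j}-p^{2k+1}}=\alpha'_k\,v_{k-j}\,\alpha_j\ ,\qquad v_l=\frac{c\,p^{l/2}}{1-p^{2l+1}}\ ,$$
where $c>0$, $\alpha_j=1+O(p^{2j})$ and $\alpha'_k=1+O(p^{2k})$. The $v_l$ decay exponentially as $l\to\pm\infty$, so $v(w)=\sum_{l\in\Z}v_lw^l$ is real analytic on the unit circle.

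Identify $\ell^2(\Z_+)$ with $L^2_+$, and write $\mathcal T_f$ for the Toeplitz operator of symbol $f$. Then $V\equiv\mathcal T_v$. For smooth symbols we have $\mathcal T_f\mathcal T_g\equiv\mathcal T_{fg}$, and a compact Toeplitz operator is zero. Since $V$ is unitary, it follows that $|v|=1$.

For the alternating datum, $N=\{0\}$ and $W=V^*EVE$, where $E={\rm diag}((-1)^j)$. Hence
$$W\equiv\mathcal T_h\ ,\qquad h(w)=\overline{v(w)}\,v(-w)\ .$$
The function $h$ is unimodular and real analytic. It is not constant, because $v_0$ and $v_1$ are both nonzero. Thus the multiplication by $h$ on $L^2(\T)$ is purely absolutely continuous.

Suppose that the datum lies in the range. The spectrum of $|H|$ is a compact subset of $(0,\infty)$, so Proposition \ref{crit} gives $P_\ac(W)=0$. Since $W\Pi\equiv\Pi h$, Lemma \ref{transfer} shows that $\Pi(h^nf)\to0$ for every $f\in L^2(\T)$. On the other hand, the $v_l$ are real, so $h(-\overline w)=h(w)$. The substitution $\check f(w)=f(-\overline w)$ reverses frequencies. Hence
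$$\|f\|^2=\|h^nf\|^2\le\|\Pi(h^nf)\|^2+\|\Pi(h^n\check f)\|^2\longrightarrow0\ ,$$
which is absurd. \qed

\begin{remark}\label{rotor}
Multiply $\Psi_{s_{2j+1}}$ by an arbitrary unimodular constant $\omega_j$. Then $W\equiv\mathcal T_h\,{\rm diag}(\omega_j)$, and the datum lies in the range exactly when $W$ has no absolutely continuous spectrum. Up to a trace class term, $W$ is a kicked rotor on the half-line, with kick $h$ and arbitrary phases $\omega_j$. Any closed form description of the range would have to decide this spectral question for every sequence $(\omega_j)$.
\end{remark}

\section{Evolution under the cubic Szeg\H{o} flow}\label{szego}

\subsection{Proof of Theorem \ref{flow}}
Let $(H,K,u)$ be the Hankel triple of $u=u(0)$. The explicit formula of \cite{GG3}, extended to $L^2_+$ in \cite{GP3}, reads
$$u(t)(z)=\big((I-ze^{-itH_u^2}e^{itK_u^2}S^*)^{-1}e^{-itH_u^2}u\,\big|\,1\big)\ .$$
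Moreover $\|u(t)\|=\|u\|$, by \cite[Theorem 1.2]{GP3}.

Consider the minimal triple $(e^{itH^2}H,\,e^{itK^2}K,\,u)$. It has the same $|H|$, $|K|$, $\xi$ and $P$ as the original one. Its contraction is $e^{itK^2}Te^{-itH^2}$, and its vector $q$ is $e^{itH^2}q$. Hence its function $\cF u$ is $u(t)$. By Proposition \ref{hankel}, it is equivalent to the Hankel triple of $u(t)$.

Its conjugations are $J_t=e^{itH^2}J$ and $J'_t=e^{itK^2}J'$. Since $H^2=K^2$ on $N$ and $J'$ is antilinear, $J'_tPJ_t=J'PJ$. In \eqref{direct}, only the vectors $Ju$ and $J'u$ are therefore changed, and the result follows. \qed

\subsection{Application to almost periodicity}
Fix a datum with $\rho$ and $\rho'$ purely atomic, and multiply each Schur function attached to a positive atom by a unimodular constant. These constants range over a compact metrizable torus. By dominated convergence, $\Theta(\la)$ is strongly continuous on this torus. By \eqref{inverse} and \eqref{Plancherel}, $u_\Lambda$ is weakly continuous on it, with values in $L^2_+$.

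In the setting of Theorem \ref{discrete}, the whole torus lies in the range of $\Phi$. So $\|u_\Lambda\|$ is constant, and $u_\Lambda$ is continuous in norm. By Theorem \ref{flow}, $u(t)$ is the composition of this map with a one-parameter subgroup of the torus. It is therefore almost periodic.

Now take the datum $\Psi=\Psi'=1$ of Theorem \ref{counter}, with $p$ transcendental. The numbers $s_r^2$ are linearly independent over the rationals. By Kronecker's theorem, there are times $t_n$ such that $\Phi(u(t_n))$ tends to the alternating datum $\Lambda$. Then $u(t_n)\to u_\Lambda$ weakly, while
$$\|u_\Lambda\|<\|u(0)\|=\|u(t_n)\|$$
by Theorems \ref{main} and \ref{counter}. No subsequence converges in $L^2_+$. This proves Corollary \ref{ap}. \qed

\appendix
\section{Pearson's theorem for unitary operators}

We prove Lemma \ref{transfer} by the argument of Pearson \cite{Pe}, written in discrete time. Factor $W_2Y-YW_1=R_2^*R_1$, with $R_1,R_2$ Hilbert--Schmidt. By density, it suffices to consider a vector $x$ whose spectral measure for $W_1$ has a density bounded by some $c$. Put $x_n=W_1^nx$. Then $\sum_n\|Bx_n\|^2\le c\|B\|_{HS}^2$ for every Hilbert--Schmidt operator $B$. In particular,
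$$\e_n^2:=\sum_{k\ge n}\|R_1x_k\|^2\to0\ .$$

The vectors $z_n=W_2^{-n}Yx_n$ satisfy $z_{n+1}-z_n=-W_2^{-n-1}R_2^*R_1x_n\to0$, and
\begin{multline*}
(z_{m+1}|z_{n+1})-(z_m|z_n)\\
=-(R_1x_m|R_2W_2^{m-n}Yx_{n+1})-(R_2W_2^{n+1-m}Yx_m|R_1x_n)\ .
\end{multline*}
Sum this identity along the diagonal $(m+k,n+k)$ and apply the Cauchy--Schwarz inequality. We obtain, with a constant $c'$ independent of $m,n$ and $k\ge0$,
$$\big|\,\|z_{m+k}-z_{n+k}\|^2-\|z_m-z_n\|^2\,\big|\le c'(\e_m+\e_n)\ .$$
Letting $k\to\infty$ gives $\|z_m-z_n\|^2\le c'(\e_m+\e_n)$. Thus $z_n$ has a limit $z_\infty$.

The map $x\mapsto z_\infty$ is bounded and intertwines $W_1$ with $W_2$, so $z_\infty\in\Ran P_\ac(W_2)$. Finally,
$$Yx_n=FYx_n=FW_2^nz_\infty+o(1)\longrightarrow0\ .\qed$$

\end{document}
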